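\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[UKenglish]{babel}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{notation}[theorem]{Notation}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cantor}{2^{\omega}}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\supp}{supp}

\begin{document}

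\title{Universal differentiability and determinacy}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that if a Borel subset of $\R^n$ contains a point of differentiability of every Lipschitz function, then so does one of its compact subsets. For $n\ge2$ this cannot be proved in Zermelo set theory with choice, and the same statement for analytic sets holds if and only if every real has a sharp.
\end{abstract}

\maketitle

\section{Introduction}

This paper is about the converse to Rademacher's theorem for real-valued functions of several variables. For many classes of functions, the sets on which differentiability can fail are the Lebesgue null sets, and the effective form of this fact characterises a notion of randomness. On the line this is so for nondecreasing functions \cite{BMN} and for Lipschitz functions \cite{FKNS}. In higher dimensions there is the following result of Galicki.

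\begin{theorem}[\cite{Galicki}]
A point of $\R^n$ is computably random exactly when it is a point of differentiability of all computable monotone maps $\R^n\to\R^n$.
\end{theorem}

Computable Lipschitz functions are differentiable at such points too \cite{GT}. For a single Lipschitz function $\R^n\to\R$, however, null sets are no longer the right notion. Write $D(f)$ for the set of points at which $f$ is differentiable. Call $E\subseteq\R^n$ \emph{$m$-universal} if it meets $D(f)$ for every Lipschitz $f:\R^n\to\R^m$. The $1$-universal sets are known as universal differentiability sets, and we simply call them \emph{universal}.

Preiss \cite{Preiss} discovered that null universal sets exist when $n\ge2$. Dor\'e and Maleva \cite{DoreMaleva} constructed compact ones, Dymond and Maleva \cite{DymondMaleva} reduced their Minkowski dimension to one, and Preiss and Speight \cite{PreissSpeight} found null $m$-universal sets for all $m<n$. Much less is known about arbitrary universal sets. The non-universal sets do not even form an ideal \cite{CPT}. A basic question, which to our knowledge is due to Godefroy (see \cite{Dymond}), asks whether every universal set contains a closed universal set. Some definability has to be assumed (Remark \ref{r:bernstein}). For Borel sets we show that the answer is positive, and that points of differentiability can then be found by an algorithm.

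\begin{theorem}\label{t:borel}
Let $n,m\ge1$ and let $E\subseteq\R^n$ be Borel. The following are equivalent:
\begin{enumerate}
\item $E$ is $m$-universal;
\item $E$ has a compact $m$-universal subset;
\item relative to some fixed oracle, there is an algorithm which computes a point of $E\cap D(f)$ from any name of a $1$-Lipschitz map $f:\R^n\to\R^m$.
\end{enumerate}
\end{theorem}

The proof uses the determinacy of Borel games. Our second theorem shows that strong set-theoretic tools are unavoidable, and it settles the question for analytic sets. Here $\mathsf{ZC}$ is Zermelo set theory with choice, that is, $\mathsf{ZFC}$ with Separation but without Replacement.

\begin{theorem}\label{t:strength}
Let $n\ge2$. The following are equivalent:
\begin{enumerate}
\item every analytic universal set in $\R^n$ has a compact universal subset;
\item every coanalytic universal set in $\R^n$ has a compact universal subset;
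\item all analytic games are determined;
\item $a^{\#}$ exists for every real $a$.
\end{enumerate}
Moreover, $\mathsf{ZC}$ does not prove that every Borel universal set in $\R^n$ has a compact universal subset.
\end{theorem}

Thus (1), a statement about Lipschitz functions on Euclidean space, is a large cardinal axiom. In particular it fails if $V=L$. The reason is that, inside a suitable compact set, universality is governed by Martin's cone measure on the Turing degrees (Theorem \ref{t:cone}). It also follows that recognising the Borel sets on which a real-valued Lipschitz function can be nowhere differentiable is exactly as hard as deciding who wins a Borel game (Corollary \ref{c:complexity}).

The closest earlier result is Dymond's theorem \cite{Dymond} that a universal set is never a countable union of relatively closed non-universal sets. A version of it is a step in our proof. Games have been used before to find compact subsets of sets that are not $\sigma$-porous \cite{FZ}, and in the theory of compact covering maps \cite{DSR}.

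Section \ref{s:compact} goes from determinacy to compact subsets, by a diagonal argument. Section \ref{s:cones} goes in the opposite direction, by coding oracles into points of differentiability. Its analytic input consists of the theorem of Dymond and Maleva and a theorem of Alberti, Cs\"ornyei and Preiss.

\section{Compact subsets of universal sets}\label{s:compact}

A \emph{name} of a continuous map $f$ is an oracle which, given a rational point $q$ and $k\in\N$, returns a rational vector within $2^{-k}$ of $f(q)$. In Theorem \ref{t:borel}(3) the point may depend on the name.

All our games are games of perfect information of length $\omega$ between Players I and II, with countably many possible moves. A game is \emph{determined} if one of the players has a winning strategy. Martin \cite{Martin75} proved that all games with Borel payoff are determined. We refer to \cite{Kechris} for descriptive set theory.

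For a Lipschitz map $f$ defined near $x$, put
\[
\alpha_x(f)=\inf_{L}\ \limsup_{h\to0}\frac{|f(x+h)-f(x)-Lh|}{|h|},
\]
where $L$ ranges over linear maps. This is a seminorm in $f$. It vanishes exactly when $f$ is differentiable at $x$, since in the case $\alpha_x(f)=0$ any minimising sequence of linear maps is Cauchy. Moreover, $\alpha_x(f)<s$ if and only if there are rational numbers $s'<s$ and $\delta>0$ and a rational matrix $L$ such that
\begin{equation}\label{e:alpha}
|f(x+h)-f(x)-Lh|\le s'|h|\quad\text{for all }h\in\Q^n\text{ with }|h|<\delta.
\end{equation}
Hence the relation $x\in D(f)$ is $F_{\sigma\delta}$ in the pair $(f,x)$, where maps carry the topology of uniform convergence.

\subsection{Diagonalisation and overview of the proof}

Consider a game in which I reveals a Lipschitz map $g$ with increasing precision, while II gradually selects a point $x$. Player II wants $x\in E\cap D(g)$. Normalised Lipschitz maps form a compact family, so a winning strategy for II produces a compact $m$-universal subset of $E$.

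The difficulty is to exclude a winning strategy for I. Such a strategy gives a different map $g^x$ for each point $x$, and we need one map which fails to be differentiable at all points of $E$. We will use the diagonal $x\mapsto g^x(x)$. It is tangent to $g^x$ at $x$, provided that I has to reveal his map much faster than II reveals her point, and that different moves of II lead to points a definite distance apart. The latter requires a totally disconnected playing field. We reach one by means of two facts:
\begin{itemize}
\item (\emph{removal property}) points with a coordinate in a given null subset of $\R$ can be discarded;
\item (\emph{localisation property}) if an $m$-universal set is covered by countably many compact sets, then its part in one of them is $m$-universal.
\end{itemize}

\subsection{Removal property}

We use Zahorski's theorem \cite{Zahorski} in the following uniform form.

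\begin{theorem}[see \cite{FowlerPreiss}]\label{t:zahorski}
For every null $G_\delta$ set $N\subseteq\R$ there is a $1$-Lipschitz function $\zeta:\R\to\R$ which is differentiable at every point outside $N$, and which has upper derivative $1$ and lower derivative $-1$ at every point of $N$.
\end{theorem}

\begin{lemma}\label{l:removal}
If $E\subseteq\R^n$ is $m$-universal and $N\subseteq\R$ is a null $G_\delta$ set, then $E\cap(\R\setminus N)^n$ is $m$-universal.
\end{lemma}

\begin{proof}
Let $f:\R^n\to\R^m$ be Lipschitz. After scaling we have $\Lip(f)\le1$. With $\zeta$ from Theorem \ref{t:zahorski}, put
\[
g(x)=f(x)+\Big(2\sum_{i=1}^n\zeta(x_i),0,\dots,0\Big)
\]
and choose $x\in E\cap D(g)$. If some $x_i$ belonged to $N$, the difference quotients of the first component of $g$ in the $i$th coordinate direction would have upper limit at least $1$ and lower limit at most $-1$. So $x\in(\R\setminus N)^n$. Then $g-f$ is differentiable at $x$, and therefore so is $f$.
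\end{proof}

\begin{remark}\label{r:bernstein}
By the lemma, no countable set is universal. A Bernstein set is universal, because each $D(f)$ contains a perfect set, but all its closed subsets are countable. So Theorem \ref{t:borel} does not extend to arbitrary sets.
\end{remark}

\subsection{Localisation property}

For $m=1$ the next lemma is contained in \cite{Dymond}. We give a proof which covers all $m$.

\begin{lemma}\label{l:local}
Let $C_1\subseteq C_2\subseteq\cdots$ be nonempty compact subsets of $\R^n$, and let $E\subseteq\bigcup_jC_j$ be $m$-universal. Then $E\cap C_j$ is $m$-universal for some $j$.
\end{lemma}

\begin{proof}
Suppose that for each $j$ there is a Lipschitz map $f_j:\R^n\to\R^m$ with $E\cap C_j\cap D(f_j)=\emptyset$. Multiplying by a smooth cutoff equal to $1$ near $C_j$, we may assume that $f_j$ is bounded.

We first make $f_j$ smooth outside $C_j$. Fix $j$, and let $(\psi_i)_{i\ge1}$ be a locally finite smooth partition of unity on $\R^n\setminus C_j$ whose members have compact support in that set. Put
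\[
\epsilon_i=2^{-i}\,\frac{\min\{1,\dist(\supp\psi_i,C_j)^2\}}{1+\Lip(\psi_i)},
\]
and let $f_{j,i}$ be a mollification of $f_j$ with $\|f_{j,i}-f_j\|_\infty\le\epsilon_i$. Define
\[
g_j=f_j+\sum_i\psi_i\,(f_{j,i}-f_j),\qquad \varphi_{j+1}=\sum_i\epsilon_i\psi_i.
\]
Both series converge uniformly. By the product rule, their partial sums have Lipschitz constants at most $2\Lip(f_j)+1$ and $1$ respectively. So $g_j$ and $\varphi_{j+1}$ are bounded and Lipschitz. Outside $C_j$, the map $g_j=\sum_i\psi_if_{j,i}$ is smooth and $\varphi_{j+1}$ is smooth and positive. We also have
\[
|g_j-f_j|\le\dist(\cdot,C_j)^2,\qquad 0\le\varphi_{j+1}\le\dist(\cdot,C_j)^2 .
\]
In particular, $g_j$ is not differentiable at any point of $E\cap C_j$.

Let $\varphi_1=1$. Choose $c_j>0$ with $c_j\|g_j\|_\infty\le2^{-j}$ and $\Lip(c_j\varphi_jg_j)\le2^{-j}$, and consider the Lipschitz map $g=\sum_jc_j\varphi_jg_j$. Let $x\in E$, and let $j$ be least with $x\in C_j$. The terms with index below $j$ are smooth near $x$. The sum of the terms with index above $j$ has norm at most $|y-x|^2$ at any point $y$, so it is differentiable at $x$. The $j$th term is not differentiable at $x$, because $\varphi_j$ is smooth and positive near $x$. Thus $E\cap D(g)=\emptyset$, a contradiction.
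\end{proof}

\begin{notation}
Fix nonempty compact sets $S_1\subseteq S_2\subseteq\cdots$ of irrational numbers whose union has null complement in $\R$. Fix a null $G_\delta$ set $N$ which contains this complement and, for every $j$, all points of $S_j$ that are not Lebesgue density points of $S_j$. Put
\[
C_j=(S_j)^n,\qquad X_j=(S_j\setminus N)^n.
\]
\end{notation}

Each $C_j$ is compact and totally disconnected. The coordinates of a point of $X_j$ are density points of $S_j$, so
\begin{equation}\label{e:dense}
\dist(y,C_j)=o(|y-x|)\quad\text{as }y\to x,\text{ for every }x\in X_j.
\end{equation}
Applying Lemma \ref{l:removal} and then Lemma \ref{l:local}, we obtain the following.

\begin{corollary}\label{c:reduction}
A set $E\subseteq\R^n$ is $m$-universal if and only if $E\cap X_j$ is $m$-universal for some $j$.
\end{corollary}

\subsection{The differentiability game}

Fix $j$ and write $C=C_j$. Choose finite partitions $\cP_0=\{C\},\cP_1,\cP_2,\dots$ of $C$ into nonempty compact sets, each refining the previous one, such that for $k\ge1$ the members of $\cP_k$ have diameter at most $2^{-k}$. Let $s_k>0$ be a lower bound for the distances between distinct members of $\cP_k$. Choose $\delta_k>0$ with
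\begin{equation}\label{e:delta}
\delta_k\le s_{k+1}^2,\qquad\delta_{k+1}\le\delta_k/2\qquad(k\ge0).
\end{equation}

Let $\Omega$ be a closed ball of integer radius about the origin which contains $C$ in its interior. Let $\cL$ be the set of $1$-Lipschitz maps $g:\Omega\to\R^m$ with $g(0)=0$. It is compact in the supremum norm, so we may fix a finite $\delta_k/2$-net $\cF_k\subseteq\cL$ for each $k$.

\begin{definition}
Let $E\subseteq\R^n$. The game $\cG_j(E)$ starts with $P_0=C$. In round $k=0,1,2,\dots$,
\begin{itemize}
\item I plays $g_k\in\cF_k$, subject to $\|g_k-g_{k-1}\|_\infty\le2\delta_{k-1}$ if $k\ge1$;
\item II then plays $P_{k+1}\in\cP_{k+1}$ with $P_{k+1}\subseteq P_k$.
\end{itemize}
The \emph{outcome} is the pair $(g,x)$, where $g=\lim_kg_k$ and $\{x\}=\bigcap_kP_k$. Player II wins if $x\in E\cap X_j$ and $g$ is differentiable at $x$. Otherwise I wins.
\end{definition}

Both players always have a legal move. By \eqref{e:delta} the limit $g\in\cL$ exists, and
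\begin{equation}\label{e:limit}
\|g-g_k\|_\infty\le4\delta_k.
\end{equation}
The outcome is a continuous function of the play. Hence, if $E$ is Borel, analytic or coanalytic, then so is the set of plays won by II. The next two lemmas hold for an arbitrary set $E$.

\begin{lemma}\label{l:I}
If $E\cap X_j$ is $m$-universal, then I has no winning strategy in $\cG_j(E)$.
\end{lemma}

\begin{proof}
Fix a strategy for I. For $x\in C$, let $P_k(x)$ be the member of $\cP_k$ containing $x$. Let $(g^x,x)$ be the outcome when II plays these sets and I follows the strategy.

Let $x,y\in C$ be distinct, and let $k$ be largest with $P_k(x)=P_k(y)$. The move $g_k$ depends only on $P_0,\dots,P_k$, so it is the same in both plays. Also $|x-y|\ge s_{k+1}$. By \eqref{e:limit} and \eqref{e:delta},
\[
\|g^x-g^y\|_\infty\le8\delta_k\le8|x-y|^2 .
\]
Define $f(y)=g^y(y)$ for $y\in C$. Then
\begin{equation}\label{e:tangent}
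|f(y)-g^x(y)|\le8|y-x|^2\quad\text{for all }x,y\in C.
\end{equation}
Since $g^x$ is $1$-Lipschitz and $g^x(x)=f(x)$, it follows that
\[
|f(y)-f(x)|\le(1+8\diam C)\,|y-x|.
\]
Extend $f$ to a Lipschitz map $\R^n\to\R^m$. By assumption there is a point $x\in E\cap X_j\cap D(f)$.

The map $u=f-g^x$ is Lipschitz on $\Omega$. For $y\in\Omega$ let $y'$ be a nearest point of $C$, so that $|y'-x|\le2|y-x|$. By \eqref{e:tangent} and \eqref{e:dense},
\[
|u(y)|\le32|y-x|^2+\Lip(u)\dist(y,C)=o(|y-x|)\quad\text{as }y\to x.
\]
Hence $g^x=f-u$ is differentiable at $x$. So II defeats the strategy by playing the sets $P_k(x)$.
\end{proof}

\begin{lemma}\label{l:II}
If II has a winning strategy in $\cG_j(E)$, then $E$ satisfies (2) and (3) of Theorem \ref{t:borel}.
\end{lemma}

\begin{proof}
The legal sequences of moves of I form a closed subset of the compact space $\prod_k\cF_k$. Given such a sequence, the strategy produces a point of $E$ which depends continuously on it. Let $K\subseteq E$ be the compact set of all points obtained in this way.

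Let $f:\R^n\to\R^m$ be $1$-Lipschitz, and let $g\in\cL$ be the restriction of $f-f(0)$ to $\Omega$. For each $k$ choose $g_k\in\cF_k$ with $\|g_k-g\|_\infty<\delta_k$. These moves are legal and converge to $g$. The strategy answers them with a point of $K\cap D(f)$. So $K$ is $m$-universal.

Now take an oracle which codes the strategy, rational values for the $\delta_k$ (we may assume that they are rational), names of the members of each $\cF_k$, and a rational point within $2^{-k}$ of each member of $\cP_k$. The distance between two members of $\cL$ can be computed from their names, by evaluating them on finite grids. So from a name of $f$ we can find suitable $g_k$ by search. Applying the strategy, we obtain the sets $P_k$, and hence the point to any precision.
\end{proof}

\subsection{Main result}

\begin{theorem}\label{t:det}
Let $\Gamma$ be the class of Borel, of analytic or of coanalytic sets, and suppose that all games with payoff in $\Gamma$ are determined. Then conditions (1)--(3) of Theorem \ref{t:borel} are equivalent for every $E\subseteq\R^n$ in $\Gamma$.
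\end{theorem}

\begin{proof}
Each of (2) and (3) clearly implies (1). Assume (1). By Corollary \ref{c:reduction}, some $E\cap X_j$ is $m$-universal. The game $\cG_j(E)$ is determined; it does not matter which player's payoff is required to lie in $\Gamma$, since a dummy first move exchanges their roles. By Lemma \ref{l:I} the winner is II, and Lemma \ref{l:II} gives (2) and (3).
\end{proof}

Theorem \ref{t:borel} now follows from Borel determinacy. For instance, any Borel null set containing the set of Preiss and Speight \cite{PreissSpeight} has a compact $m$-universal subset.

\section{Cones of Turing degrees}\label{s:cones}

We now want to recover determinacy from the existence of compact universal subsets. It is useful to see first why this is impossible when $n=1$.

\begin{example}[On the real line]
By Lebesgue's theorem and Theorem \ref{t:zahorski}, a subset of $\R$ is universal exactly when it is not null. Analytic sets are measurable, so $\mathsf{ZFC}$ proves that an analytic universal subset of $\R$ has a compact universal subset. Note also that the reals which compute a given noncomputable sequence form a null set. On the line, therefore, we cannot in general choose a point of differentiability which carries prescribed information.
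\end{example}

In the rest of the paper $n\ge2$ and $m=1$. We begin with the facts about Turing degrees that we need.

\subsection{Turing determinacy}

For $A,B\in\cantor$ we write $A\le_TB$ if $B$ computes $A$. The join of $A$ and $B$ is $A\oplus B$, and $A''$ is the second Turing jump of $A$. A set $\cA\subseteq\cantor$ is \emph{invariant} if it is closed under Turing equivalence $\equiv_T$. A \emph{cone} is a set of the form $\{A:B\le_TA\}$, and $\cA$ is \emph{cofinal} if it meets every cone.

\emph{Turing determinacy} for a class $\Gamma$ says that every invariant set in $\Gamma$ contains a cone or is disjoint from a cone. Equivalently, every cofinal invariant set in $\Gamma$ contains a cone. The first formulation shows that analytic and coanalytic Turing determinacy are the same statement.

\begin{theorem}[Martin \cite{Martin68,Martin75}]\label{t:martin}
Borel Turing determinacy holds. For each fixed finite $k$, Turing determinacy for $\boldsymbol{\Sigma}^0_k$ sets is provable in $\mathsf{ZC}$.
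\end{theorem}

\begin{theorem}[Friedman \cite{Friedman}]\label{t:friedman}
Borel Turing determinacy is not provable in $\mathsf{ZC}$.
\end{theorem}

\begin{theorem}[Martin \cite{Martin68,Martin70}, Harrington \cite{Harrington}]\label{t:harrington}
The following are equivalent: all analytic games are determined; analytic Turing determinacy holds; $a^\#$ exists for every real $a$.
\end{theorem}

\subsection{The main idea}

We will prove the following theorem, which translates both sides of Turing determinacy into statements about differentiability.

\begin{theorem}\label{t:cone}
There are a compact set $G\subseteq\R^n$ of Hausdorff dimension at most one and a Borel map $J:G\to\cantor$ such that, for every invariant $\cA\subseteq\cantor$,
\begin{enumerate}
\item $J^{-1}(\cA)$ is universal if and only if $\cA$ is cofinal;
\item $J^{-1}(\cA)$ has a compact universal subset if and only if $\cA$ contains a cone.
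\end{enumerate}
\end{theorem}

The point is that an oracle can be coded into a point of differentiability in $G$ in two independent ways.

The first way is available to whoever chooses the point. The set $G$ is a union of continuum many translates of one universal set, and no three of the translates meet. Any of them may be used to find a point of differentiability, and the point then essentially identifies the translate.

The second way is available to whoever chooses the function. The set $G$ is so small that two Lipschitz functions $F_1,F_2$ have no common point of differentiability in it. A point of $G$ at which $F_1+tF_2$ is differentiable then determines $t$.

\subsection{Construction of $G$ and $J$}

We rely on two known results. The second holds for all planar null sets, but we need only the compact case.

\begin{theorem}[Dymond and Maleva \cite{DymondMaleva}]\label{t:DM}
There is a compact universal set $K\subseteq\R^n$ of upper Minkowski dimension one.
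\end{theorem}

\begin{theorem}[Alberti, Cs\"ornyei and Preiss \cite{ACP05,ACP10}]\label{t:ACP}
For every compact null set in $\R^2$ there is a Lipschitz map $\R^2\to\R^2$ which is differentiable at no point of that set.
\end{theorem}

Fix $K$ as in Theorem \ref{t:DM}. By the product inequality for Hausdorff dimension \cite[Chapter 8]{Mattila},
\begin{equation}\label{e:product}
\dim_H(Y\times K)\le\dim_HY+1
\end{equation}
for every nonempty Borel subset $Y$ of a Euclidean space.

\begin{lemma}\label{l:translates}
There is a continuous injection $v:\cantor\to\R^n$ whose image has Hausdorff dimension zero, such that each point of $\R^n$ belongs to $K+v(A)$ for at most two $A\in\cantor$.
\end{lemma}

\begin{proof}
Let $T$ be the set of triples $(v_1,v_2,v_3)\in(\R^n)^3$ for which the three sets $K+v_i$ have a common point. It is closed, since $K$ is compact. It is also the image of $\R^n\times K^3$ under the linear map
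\[
(x,y_1,y_2,y_3)\mapsto(x-y_1,x-y_2,x-y_3).
\]
By \eqref{e:product}, $\dim_HT\le n+3$. As $n\ge2$, this is less than $3n$, so $T$ is nowhere dense.

The Kuratowski--Mycielski theorem \cite[Theorem 19.1]{Kechris} now gives a Cantor set in $\R^n$ such that no triple of distinct points of it lies in $T$. Inside it, construct a smaller Cantor set whose $k$th stage consists of $2^k$ pieces of diameter at most $2^{-k^2}$. This set has Hausdorff dimension zero. Let $v$ be a homeomorphism of $\cantor$ onto it.
\end{proof}

Put
\[
G=\bigcup_{A\in\cantor}\big(K+v(A)\big).
\]
This is a Lipschitz image of $v(\cantor)\times K$. So it is compact, and $\dim_HG\le1$ by \eqref{e:product}. Its projection onto the first two coordinates is therefore a compact null set. Composing this projection with the map from Theorem \ref{t:ACP}, we obtain Lipschitz functions $F_1,F_2:\R^n\to\R$ with
\begin{equation}\label{e:pair}
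G\cap D(F_1)\cap D(F_2)=\emptyset .
\end{equation}

Fix $p\in\cantor$ relative to which the four continuous maps $v$, $\dist(\cdot,K)$, $F_1$ and $F_2$ are computable. For $x\in\R^n$, let $\hat x\in\cantor$ code the set of pairs $(i,q)$ with $q\in\Q$ and $q<x_i$. Define
\[
J(x)=(\hat x\oplus p)''\qquad(x\in G).
\]
This is a Borel map.

\subsection{Coding into points of differentiability}

\begin{lemma}\label{l:point}
For every Lipschitz $f:\R^n\to\R$, the set $J(G\cap D(f))$ is cofinal.
\end{lemma}

\begin{proof}
Let $A\in\cantor$. Translates of universal sets are universal, so there is a point $x\in(K+v(A))\cap D(f)$. The set
\[
\{B\in\cantor:\dist(x-v(B),K)=0\}
\]
is a $\Pi^0_1$ class relative to $\hat x\oplus p$. It contains $A$, and it has at most two members by Lemma \ref{l:translates}. An isolated member of such a class is computable from the oracle. Hence $A\le_T\hat x\oplus p\le_TJ(x)$.
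\end{proof}

\begin{lemma}\label{l:function}
For every universal set $S\subseteq G$, the set $J(S)$ is cofinal.
\end{lemma}

\begin{proof}
Let $A\in\cantor$ and $t=\sum_{i\ge0}A(i)4^{-i-1}$. Any oracle which computes arbitrarily good approximations to $t$ computes $A$. Choose $x\in S\cap D(F_1+tF_2)$.

If $F_2$ were differentiable at $x$, then $F_1$ would be too, contrary to \eqref{e:pair}. So $\alpha_x(F_2)>0$. Since $\alpha_x$ is a seminorm which vanishes at $F_1+tF_2$, and $t\ge0$, we have
\[
t=\frac{\alpha_x(F_1)}{\alpha_x(F_2)} .
\]
By \eqref{e:alpha}, the sets $\{s\in\Q:\alpha_x(F_i)<s\}$ are $\Sigma^0_2$ relative to $\hat x\oplus p$. So $J(x)$ computes both $\alpha_x(F_1)$ and $\alpha_x(F_2)$, and hence $t$. Thus $A\le_TJ(x)$.
\end{proof}

For $S\subseteq G$, define the invariant set
\[
[S]=\{A\in\cantor:A\equiv_TJ(x)\text{ for some }x\in S\}.
\]

\begin{lemma}\label{l:saturation}
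If $S\subseteq G$ is $F_{\sigma\delta}$ and $J(S)$ is cofinal, then $[S]$ contains a cone. This is provable in $\mathsf{ZC}$.
\end{lemma}

\begin{proof}
Let $(\Phi_e)$ enumerate the Turing functionals. Since $\hat x\le_TJ(x)$, we have $A\in[S]$ if and only if there is an $e$ such that
\begin{enumerate}
\item $\Phi_e^A$ is total and equals $\hat x$ for some $x\in\R^n$;
\item $A\equiv_T(\Phi_e^A\oplus p)''$;
\item the point $x$ from (1) lies in $S$.
\end{enumerate}
Conditions (1) and (2) are arithmetical in $A\oplus p$ and do not involve $S$. On the set where (1) holds, $x$ is a continuous function of $A$, so there (3) defines a relatively $F_{\sigma\delta}$ set. It follows that $[S]$ is $\boldsymbol{\Sigma}^0_k$ for a fixed finite $k$ which does not depend on $S$. As $[S]$ is invariant and cofinal, Theorem \ref{t:martin} applies.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:cone}]
(1) If $J^{-1}(\cA)$ is universal, then $\cA$ is cofinal by Lemma \ref{l:function}. Conversely, let $\cA$ be cofinal and let $f:\R^n\to\R$ be Lipschitz. The set $G\cap D(f)$ is $F_{\sigma\delta}$. By Lemmas \ref{l:point} and \ref{l:saturation}, $[G\cap D(f)]$ contains a cone, and so it meets $\cA$. Since $\cA$ is invariant, there is an $x\in G\cap D(f)$ with $J(x)\in\cA$. Hence $J^{-1}(\cA)$ is universal.

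(2) Let $S\subseteq J^{-1}(\cA)$ be compact and universal. By Lemmas \ref{l:function} and \ref{l:saturation}, $[S]$ contains a cone, and $[S]\subseteq\cA$ by invariance. Conversely, suppose that $\cA$ contains a cone. The preimage of this cone under $J$ is Borel, and it is universal by (1). By Theorem \ref{t:borel} it has a compact universal subset.
\end{proof}

\subsection{Application to determinacy}

\begin{proposition}\label{p:reversal}
Let $\Gamma$ be the class of Borel, of analytic or of coanalytic sets. The following implication is provable in $\mathsf{ZC}$: if every universal subset of $\R^n$ in $\Gamma$ has a compact universal subset, then Turing determinacy holds for $\Gamma$.
\end{proposition}

\begin{proof}
Let $\cA\in\Gamma$ be invariant and cofinal. Since $J$ is Borel, $J^{-1}(\cA)$ belongs to $\Gamma$. It is universal by Theorem \ref{t:cone}(1), so it has a compact universal subset. By Theorem \ref{t:cone}(2), $\cA$ contains a cone.

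We have used part (1) of Theorem \ref{t:cone} and only the forward implication of part (2). Their proofs need determinacy only through Lemma \ref{l:saturation}. The remaining ingredients, including Theorems \ref{t:DM} and \ref{t:ACP}, are ordinary real analysis and computability theory, and make no use of Replacement.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:strength}]
Analytic games are determined if and only if coanalytic games are. So (3) implies (1) and (2) by Theorem \ref{t:det}. By Proposition \ref{p:reversal}, each of (1) and (2) implies analytic Turing determinacy, which is equivalent to (3) and to (4) by Theorem \ref{t:harrington}. The last assertion follows from Proposition \ref{p:reversal} and Theorem \ref{t:friedman}.
\end{proof}

Finally, we determine the complexity of universality for Borel sets. A subscript $a$ denotes the section of a set at $a$.

\begin{corollary}\label{c:complexity}
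For $Z\subseteq\cantor$ the following are equivalent:
\begin{enumerate}
\item there is a Borel set $E\subseteq\cantor\times\R^n$ with $Z=\{a:E_a\text{ is universal}\}$;
\item there is a Borel set $W\subseteq\cantor\times\N^\N$ such that $Z$ is the set of those $a$ for which I has a winning strategy in the game with payoff $W_a$.
\end{enumerate}
\end{corollary}

\begin{proof}
Assume (1). Consider the game in which the first player announces a number $j$ and then takes the role of II in $\cG_j(E_a)$. Code the moves by natural numbers, and let the first illegal move lose. The payoff is Borel jointly in $a$ and the play. By Corollary \ref{c:reduction}, Lemmas \ref{l:I} and \ref{l:II} and Borel determinacy, the first player has a winning strategy exactly when $E_a$ is universal.

Assume (2). For a strategy $\sigma$ of I and a sequence $y\in\N^\N$ of moves of II, let $\sigma*y$ be the resulting play. Put
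\[
\cA_a=\{A\in\cantor:(\exists\sigma\le_TA)(\forall y\le_TA)\ \sigma*y\in W_a\}.
\]
This set is invariant. Both quantifiers can be replaced by quantifiers over indices of Turing functionals, so the relation $A\in\cA_a$ is Borel in $(a,A)$.

If I has a winning strategy $\sigma$, then $\cA_a$ contains the cone above $\sigma$. Otherwise II has a winning strategy $\tau$. If $A$ computes both $\tau$ and a strategy $\sigma$ for I, then it computes the moves that $\tau$ makes against $\sigma$. So in this case $\cA_a$ is disjoint from the cone above $\tau$. Hence $a\in Z$ if and only if $\cA_a$ is cofinal. By Theorem \ref{t:cone}(1), we may take
\[
E=\{(a,x):x\in G\text{ and }J(x)\in\cA_a\}.\qedhere
\]
\end{proof}

\begin{remark}
The sets in (2) include all analytic sets, all coanalytic sets and their finite unions. In particular, $Z$ need be neither analytic nor coanalytic. By contrast, for an analytic family of probability measures, the set of $a$ such that some measure in the family charges $E_a$ is always analytic. So no criterion of that logical form can describe universality.

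Theorem \ref{t:borel} reduces the converse to Rademacher's theorem for Borel sets to the case of compact sets. We do not give a geometric description of the compact universal sets. We also leave open whether Theorem \ref{t:strength} holds for $m$-universal sets when $1<m<n$.
\end{remark}

\end{document}
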